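\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[hscale=0.7,vscale=0.75,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

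\begin{document}

\title{Extending morphisms from ample subvarieties by counting sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By comparing two estimates for the number of sections of a line bundle, we give a short proof
of the theorem of de Fernex and Lau on extending rationally connected fibrations from ample
subvarieties. The proof uses no rational curves and no assumption on the geometry of the fibers,
so it establishes Sommese's extendability conjecture in every codimension.
\end{abstract}

\maketitle

\section{Introduction}

The following extension problem goes back to 1976.

\begin{conjecture}[Sommese \cite{Som76}]
\label{conj}
Suppose that a smooth subvariety $Y$ of a complex projective manifold $X$ is the zero scheme of a
regular section of an ample vector bundle of rank $r$. If $\pi\colon Y\to Z$ is a morphism to a
projective variety and $\dim Y-\dim Z>r$, then $\pi$ is the restriction of a morphism $X\to Z$.
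\end{conjecture}

Sommese settled the case $r=1$, where Kodaira-type vanishing allows one to lift to $X$ the
sections that define $\pi$; see \cite{BI09} for a survey. For $r>1$ the same method requires
vanishing theorems for symmetric powers of the conormal bundle. These are available in some
situations involving toric and abelian varieties, which are treated in \cite{dFL19}. That paper
also formulates the conjecture for the larger class of ample subvarieties in the sense of
Ottem \cite{Ott12}.

A second line of work \cite{Occ06,BdFL08,dFL20} relies on rational curves in the fibers. The main
theorem of de Fernex and Lau \cite[Theorem~3.10]{dFL20} gives a unique extension of a surjective
morphism $\pi$ with $\dim Y-\dim Z>r$ from a smooth ample subvariety, under two further
hypotheses. First, $\pi$ is either a Mori contraction of pure fiber-type or contracts no divisor.
Second, outside a subset of codimension two in $Z$, each fiber is irreducible and has a very free
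rational curve in its smooth locus. This covers smooth morphisms with rationally connected fibers.
Their proof starts from the main theorem of \cite{BdFL08}, which compares rationally connected
quotients of $X$ and $Y$ and yields a rational extension. The indeterminacy is then removed using
the cone theorem and a further deformation argument.

Here we give a direct proof, in which neither hypothesis plays a role.

\begin{introtheorem}
\label{th:main}
Let $Y$ be a smooth ample subvariety of codimension $r$ in a smooth complex projective variety
$X$. Every morphism $\pi\colon Y\to Z$ to a projective variety with $\dim Y-\dim Z>r$ has a unique
extension $\widetilde\pi\colon X\to Z$.
\end{introtheorem}

This contains \cite[Theorem~3.10]{dFL20}, where the target is likewise taken to be projective. It
also implies Conjecture~\ref{conj}, by \cite[Proposition~4.5]{Ott12}. To our knowledge the
conjecture was open for $r>1$.

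The proof is a count of sections. Let $d=\dim\pi(Y)$, let $L$ be a line bundle on $X$ restricting
to $\pi^*\cO_Z(1)$, and let $A$ be very ample. The hypothesis on dimensions implies that all
cohomology groups of $L^m$ on $X$ grow at most like $m^d$ (Lemma~\ref{l:upper}). It follows that
$h^0(X,L^m\otimes A^a)$ grows at least like $m^d$ for some fixed $a$ (Lemma~\ref{l:lower}). If the
pull-back to $Y$ of a general hyperplane section of $Z$ were obstructed on some infinitesimal
neighborhood of $Y$, a discriminant computation would bound the same number by $O(m^{d-1})$
(Lemma~\ref{l:disc}). So there is no obstruction, and the sections defining $\pi$ lift to $X$.
Apart from textbook material, we use only the general properties of ample subvarieties listed in
Section~\ref{s:ample}. Nothing from \cite{BdFL08} or \cite{dFL20} is needed.

Several ingredients have precedents. The plan of lifting sections through the formal neighborhood
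and excluding base points by dimension follows \cite{Som76} and \cite[Section~6]{dFL19}.
Lemma~\ref{l:upper} is a quantitative relative of Lau's theorem on partial ampleness
\cite[Theorem~1.2]{Lau16}. Sections are bounded by expanding them along a subvariety with ample
normal bundle in \cite{Ott16,Lau17}; we do this with weights. Correcting local equations one order
at a time is Ueda's procedure \cite{Ued83}. Finally, Lemma~\ref{l:disc} can be viewed as a
nonlinear variant of Gieseker's lemma on nonsplit extensions of ample bundles \cite{Gie71}, and
its last step is the usual Hodge index argument for divisors contained in fibers.

\section{Ample subvarieties and their Lefschetz properties}
\label{s:ample}

We work over $\CC$, and varieties are irreducible. We write $L^m$ for tensor powers of a line
bundle, and use additive notation in intersection numbers.

\begin{definition}[\cite{Ott12}]
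A subvariety $Y$ of codimension $r\ge1$ in a projective variety $X$ is \emph{ample} if, on the
blow-up $X'$ of $X$ along $Y$ with exceptional divisor $E$, each coherent sheaf $\cF$ satisfies
$H^i(X',\cF(mE))=0$ for $i\ge r$ and $m\gg0$.
\end{definition}

From now on $X$ is a smooth projective variety and $Y\subset X$ is a smooth ample subvariety of
codimension $r$, with ideal sheaf $\cI$ and normal bundle $\cN$. We denote by $\widehat X$ the
formal completion of $X$ along $Y$, and we fix a very ample line bundle $A$ on $X$.

\begin{theorem}[{\cite[Theorem~5.4]{Ott12}, \cite[Theorem~III.3.4]{Har70}}]
\label{th:cd}
The bundle $\cN$ is ample, and $H^i(X\setminus Y,\cF)=0$ for all $i\ge r$ and all coherent
sheaves $\cF$. In particular, $Y$ meets every closed subvariety of $X$ of dimension at least $r$.
For $\cG$ locally free on $X$ and $i<\dim Y$, the map
$H^i(X,\cG)\to H^i(\widehat X,\widehat\cG)$ is bijective.
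\end{theorem}

\begin{theorem}[{\cite[Corollary~5.3]{Ott12}, \cite[Theorem~A]{dFL19}}]
\label{th:Pic}
If $\dim Y\ge2$, then the maps $H^1(X,\cO_X)\to H^1(Y,\cO_Y)$ and $\Pic(X)\to\Pic(Y)$ are
injective. If $\dim Y\ge3$, then the second map has finite cokernel.
\end{theorem}

We also use two standard facts about a coherent sheaf $\cF$ on a projective scheme $V$.
\emph{Fujita's vanishing theorem} \cite[Theorem~1.4.35]{Laz04} says that for $H$ ample there is
$j_0$ with $H^p(V,\cF\otimes H^j\otimes M)=0$ for all $p>0$, all $j\ge j_0$ and all nef line
bundles $M$. \emph{Asymptotic Riemann--Roch} \cite[Corollary~1.4.41]{Laz04} says that if $V$ is
irreducible of dimension $d$, $M$ is nef, and $\cF$ has length $j$ at the generic point, then
$h^0(V,\cF\otimes M^m)=j\,(M^d\cdot V_{\mathrm{red}})\,m^d/d!+O(m^{d-1})$.

The following consequence of the ampleness of $\cN$ will be applied several times.

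\begin{lemma}
\label{l:ell}
There is an integer $\ell\ge1$ with the following property. If $M$ is a line bundle on a closed
subvariety $V\subset Y$ and $H^0(V,\Sym^b\cN^*\otimes M)\ne0$, then
$H^0(V,M^\ell\otimes A^{-b})\ne0$.
\end{lemma}

\begin{proof}
Choose $\ell$ so that $\Sym^\ell\cN\otimes A^{-1}$ is globally generated. Then so is
$\Sym^{b\ell}\cN\otimes A^{-b}$. The $\ell$-th power of a nonzero section of
$\Sym^b\cN^*\otimes M$ is a nonzero section of $\Sym^{b\ell}\cN^*\otimes M^\ell$, so it pairs
nontrivially with some section of $\Sym^{b\ell}\cN\otimes A^{-b}$.
\end{proof}

\section{Counting sections on the ambient variety}
\label{s:count}

Let $\pi\colon Y\to Z$ be as in Theorem~\ref{th:main}, and set
\[
d=\dim\pi(Y),\qquad n=\dim Y-d>r.
\]
Until the proof of Theorem~\ref{th:main} we assume that $d\ge1$, so that $\dim Y\ge3$. By
Theorem~\ref{th:Pic}, we can choose an embedding $Z\subset\PP^N$ and a line bundle $L$ on $X$ with
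$L|_Y=\pi^*\cO_Z(1)$.

\begin{lemma}
\label{l:upper}
For every coherent sheaf $\cF$ on $X$ and every $i$, we have $h^i(X,\cF\otimes L^m)=O(m^d)$ as
$m\to+\infty$.
\end{lemma}

\begin{proof}
Taking a finite locally free resolution, we may assume that $\cF$ is locally free.

Let $\cG$ be any locally free sheaf on $X$. Its only nonzero local cohomology sheaf along $Y$ is
$\mathcal H^r_Y(\cG)=\varinjlim\mathcal{E}xt^r(\cO_X/\cI^j,\cG)$, which has an exhaustive
increasing filtration with quotients
\[
\cG_j:=\mathcal{E}xt^r(\cI^j/\cI^{j+1},\cG)=\cG|_Y\otimes\det\cN\otimes\Sym^j\cN,\qquad j\ge0.
\]
By Theorem~\ref{th:cd}, in degrees $\ge r$ the cohomology with supports in $Y$ surjects onto the
cohomology of $X$. Hence, for $p\ge0$ and $m\in\mathbb Z$,
\begin{equation}
\label{eq:loc}
h^{r+p}(X,\cG\otimes L^m)\le\sum_{j\ge0}h^p(Y,\cG_j\otimes L^m).
\end{equation}
Each summand is $O(|m|^d)$, by the Leray spectral sequence for $\pi$. So the sum is $O(|m|^d)$ as
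soon as the summands vanish for $j\ge j_0$, with $j_0$ independent of $m$. Since
$\cO_{\PP(\cN)}(1)$ is ample, this happens in two cases:
\begin{itemize}
\item[(a)] for $p>0$ and $m\ge0$, by Fujita's theorem on $\PP(\cN)$, because $L|_Y$ is nef;
\item[(b)] for $p>d$ and all $m$, because $R^q\pi_*\cG_j=0$ for $q>0$ and $j\gg0$ by relative
Serre vanishing, and $\dim\pi(Y)=d$.
\end{itemize}
If $i>r$, the lemma is case (a) with $\cG=\cF$. If $i\le r$, Serre duality gives
\[
h^i(X,\cF\otimes L^m)=h^{r+p}(X,\omega_X\otimes\cF^*\otimes L^{-m}),\qquad p=d+n-i.
\]
As $n>r\ge i$, we are in case (b).
\end{proof}

We do not yet know that $L$ has any positivity on $X$. Nevertheless, the bound on $h^1$ produces
sections once enough poles are allowed. For a coherent sheaf $\cF$ on a projective scheme $S$
mapping to $X$, write
\[
v(\cF)=\liminf_{m\to+\infty}\frac{h^0(S,\cF\otimes L^m)}{m^d}.
\]
By Lemma~\ref{l:upper} and the Leray spectral sequence, $h^1(S,\cF\otimes L^m)=O(m^d)$. Thus there
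is a constant $c(\cF)$ such that
\begin{equation}
\label{eq:poles}
v(\cG)\ge v(\cG/\cF)-c(\cF)\quad\text{for every coherent sheaf $\cG\supset\cF$ on $S$.}
\end{equation}

\begin{lemma}
\label{l:lower}
There is an integer $a$ such that $v(A^a)>0$ on $X$.
\end{lemma}

\begin{proof}
Let $B\subset Y$ be the intersection of $Y$ with $n$ general members of $|A|$. It is a variety of
dimension $d$ on which $L$ is nef, and $L^d\cdot B>0$. We prove by induction on $\dim S$ that for
every closed subscheme $S$ with $B\subset S\subset X$ there is an $a$ with $v(A^a|_S)>0$.

Let $S_0$ be an irreducible component of $S$ containing $B$, with its reduced structure. The sheaf
$\mathcal{H}om(\cO_{S_0},\cO_S)$ is nonzero at the generic point of $S_0$, so $\cO_{S_0}$ embeds
in $A^b|_S$ for $b\gg0$. We may therefore assume that $S$ is a variety. It then suffices to find a
projective birational morphism $\mu\colon S'\to S$ and a torsion-free sheaf $\cG$ of rank one on
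$S'$ with $v(\cG)>0$, because $\mu_*\cG$ embeds in $A^a|_S$ for $a\gg0$.

If $\dim S=d$, then $S=B$, and $v(\cO_B)>0$ by asymptotic Riemann--Roch.

If $\dim S=d+1$, let $S'$ be the normalization of $S$ and let $B'\subset S'$ be a prime divisor
mapping onto $B$. The sheaf $\cO_{S'}(jB')/\cO_{S'}$ is supported on $B'$ and has generic length
$j$. By \eqref{eq:poles} and asymptotic Riemann--Roch,
\[
v(\cO_{S'}(jB'))\ge j\,(L^d\cdot B')/d!-c(\cO_{S'}),
\]
which is positive for $j$ large.

If $\dim S\ge d+2$, choose two forms of the same large degree that vanish on $B$ and whose common
zero locus in $S$ has codimension two. Let $S'\subset S\times\PP^1$ be the closure of the graph of
the pencil they span. Each fiber $S_t$ of $S'\to\PP^1$ is a closed subscheme of $S$ with the same
support as the corresponding member of the pencil. So it contains $B$, and the induction
hypothesis applies to it. Since $\PP^1(\CC)$ is uncountable, there are an integer $a$, a number
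$\epsilon>0$ and infinitely many distinct points $t_1,t_2,\dots$ such that
$v(A^a|_{S_{t_i}})\ge\epsilon$. Put $\cF=\mu^*A^a$ and $\cG=\cF(S_{t_1}+\dots+S_{t_j})$. The
fibers are disjoint and have trivial normal bundle, so
$\cG/\cF\cong\bigoplus_{i\le j}A^a|_{S_{t_i}}$. By \eqref{eq:poles},
$v(\cG)\ge j\epsilon-c(\cF)$, which is again positive for $j$ large.
\end{proof}

\section{Extending sections and morphisms}
\label{s:extend}

Let $z\in H^0(Y,L|_Y)$ be the pull-back of a general linear form on $\PP^N$, and let $D\subset Y$
be its divisor. By Bertini's theorems, $D$ is smooth and each of its components has an image of
dimension $d-1$ in $Z$. Cover $X$ by affine open sets $U_\alpha$.

\begin{definition}
A \emph{system of order $k\ge1$} is a collection of lifts $f_\alpha\in H^0(U_\alpha,L)$ of $z$
such that $f_\alpha\in\cO_Xf_\beta+\cI^kL$ on $U_\alpha\cap U_\beta$ for all $\alpha,\beta$.
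\end{definition}

Any collection of lifts is a system of order $1$. Given a system of order $k$, we assign weight
$1$ to $\cI$ and weight $k$ to $f_\alpha$. That is, trivializing $L$ locally, we consider the
ideals
\[
\fa_j=\sum_{b+ke\ge j}\cI^bf_\alpha^e\subset\cO_X .
\]
They do not depend on $\alpha$, and $\fa_1$ is the ideal of $D$ in $X$. Set
$\cR_j=\fa_j/\fa_{j+1}$, and let $t_\alpha$ be the class of $f_\alpha$ in $\cR_k\otimes L$. Local
equations of $Y$, together with $f_\alpha$, form a regular sequence defining $D$. Hence the graded
$\cO_D$-algebra $\cR=\bigoplus_j\cR_j$ is locally the polynomial ring in $t_\alpha$ over
$\Sym\cN^*|_D$, with $\cN^*$ in degree $1$ and $t_\alpha$ in degree $k$.

On overlaps we have $f_\alpha\equiv uf_\beta$ modulo $\cI^kL$ for some function $u$, and $u|_Y=1$
because both sections lift $z$. So the variable changes only by a translation:
\begin{equation}
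\label{eq:transl}
t_\alpha-t_\beta\in\Sym^k\cN^*\otimes L|_D .
\end{equation}
We call a section of $\cR_k\otimes L$ \emph{monic} if on each $U_\alpha$ it has the form
$t_\alpha+q_\alpha$, with $q_\alpha$ a section of $\Sym^k\cN^*\otimes L|_D$.

\begin{lemma}
\label{l:disc}
Let $V$ be a component of $D$ over which $\cR_k\otimes L$ has no monic section. For a line bundle
$M$ on $V$, set $\delta(M)=M\cdot L^{d-1}\cdot A^{n-1}$. If $H^0(V,\cR_j\otimes M)\ne0$, then
\[
j\le(2\ell+k)\,\delta(M).
\]
\end{lemma}

\begin{proof}
The function $\delta$ is additive, integer valued, and nonnegative on effective divisors. Since
$\dim\pi(V)=d-1$, we have $\delta(L)=0$ and $\delta(A)\ge1$. By Lemma~\ref{l:ell}, for any line
bundle $M'$ on $V$,
\begin{equation}
\label{eq:deg}
H^0(V,\Sym^b\cN^*\otimes M')\ne0\quad\Longrightarrow\quad b\le\ell\,\delta(M').
\end{equation}

Let $P$ be a nonzero section of $\cR_j\otimes M$. At the generic point of $V$, the algebra $\cR$
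is a graded polynomial ring over $\CC(V)$, and $P$ splits into homogeneous irreducible factors, of
degrees $j_i$ with $\sum j_i=j$. Each factor spans a saturated subsheaf of rank one
$M_i^{-1}\subset\cR_{j_i}$, which is invertible because $V$ is smooth. This gives sections $P_i$
of $\cR_{j_i}\otimes M_i$ that vanish on no divisor. Their product vanishes on no divisor either
(Gauss's lemma), so $P/\prod P_i$ is a regular section of $M\otimes\bigotimes M_i^{-1}$, and
$\sum\delta(M_i)\le\delta(M)$. It is therefore enough to treat the case where $P$ is irreducible
over $\CC(V)$ and vanishes on no divisor of $V$.

Write locally
\[
P=p_et_\alpha^e+\dots+p_1t_\alpha+p_0,\qquad
p_i\in\Sym^{j-ki}\cN^*\otimes M\otimes L^{-i},\quad p_e\ne0 .
\]
The leading coefficient and the discriminant of a polynomial are invariant under translation of
the variable. By \eqref{eq:transl}, they define global sections on $V$.

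Suppose that $e\ge2$. The discriminant is nonzero, as $P$ is irreducible. It is a sum of monomials
$p_{i_1}\cdots p_{i_{2e-2}}$ with $i_1+\dots+i_{2e-2}=e(e-1)$, and so it is a section of
\[
\Sym^{(e-1)(2j-ke)}\cN^*\otimes M^{2e-2}\otimes L^{-e(e-1)} .
\]
Since $ke\le j$, \eqref{eq:deg} gives $j\le2j-ke\le2\ell\,\delta(M)$.

Suppose that $e\le1$. Applying \eqref{eq:deg} to $p_e$ gives $0\le j-ke\le\ell\,\delta(M)$. This
proves the lemma unless $e=1$ and $\delta(M)=0$, a case that we now exclude.

In that case $j=k$ and $P=p_1t_\alpha+p_0$, where $p_1$ is a section of $M\otimes L^{-1}$. Its
divisor $\Delta$ is nonzero, since otherwise $P/p_1$ would be monic. As $\delta(\Delta)=0$, the
number $s=\dim\pi(\Delta)$ is at most $d-2$. Cut $V$ by $s$ general members of $|L|_V|$, and then
by general members of $|A|$, down to a smooth surface $\Sigma$. It is connected because
$s<\dim\pi(V)$. By the choice of $s$,
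\[
L\cdot\Delta\cdot\Sigma=0,\qquad A\cdot\Delta\cdot\Sigma>0,\qquad L\cdot A\cdot\Sigma>0 .
\]
On each irreducible component of $\Delta$, the section $P$ restricts to $p_0$, which is thus a
nonzero global section of $\Sym^k\cN^*\otimes M$ on that component. By Lemma~\ref{l:ell}, the
class $\ell(L+\Delta)-kA$ is effective on each component, so
$(\ell(L+\Delta)-kA)\cdot\Delta\cdot\Sigma\ge0$. Hence $\Delta^2\cdot\Sigma>0$. The nef class
$L|_\Sigma$ is orthogonal to $\Delta|_\Sigma$, so it is numerically trivial by the Hodge index
theorem. This contradicts $L\cdot A\cdot\Sigma>0$.
\end{proof}

\begin{proposition}
\label{p:lift}
The section $z$ extends to a section of $L$ on $X$.
\end{proposition}

\begin{proof}
Let $(f_\alpha)$ be a system of order $k$. We claim that $\cR_k\otimes L$ has a monic section over
every component $V$ of $D$. Suppose that this fails for $V$, and take $a$ as in
Lemma~\ref{l:lower}. The number $\delta(L^m\otimes A^a)=a\,\delta(A)$ does not depend on $m$. By
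Lemma~\ref{l:disc}, there is $j_0$ such that $H^0(V,\cR_j\otimes L^m\otimes A^a)=0$ for all
$j>j_0$ and all $m$. Filter $H^0(X,L^m\otimes A^a)$ by the ideals $\fa_j$ in a neighborhood of
$V$. A nonzero section vanishes to finite order along $V$, so
\[
h^0(X,L^m\otimes A^a)\le\sum_{j\le j_0}h^0(V,\cR_j\otimes L^m\otimes A^a)=O(m^{d-1}),
\]
where the last estimate holds because $\dim\pi(V)=d-1$. This contradicts Lemma~\ref{l:lower} and
proves the claim.

Let then $(t_\alpha+q_\alpha)$ be a monic section over $D$. Lift $q_\alpha$ to a section
$g_\alpha$ of $\cI^kL$ on the affine set $U_\alpha$, and put $f'_\alpha=f_\alpha+g_\alpha$. The
$f'_\alpha$ define the same ideals $\fa_j$ as the $f_\alpha$, and
\[
f'_\alpha-f'_\beta\in\fa_{k+1}L\subset\cO_Xf'_\beta+\cI^{k+1}L .
\]
So $(f'_\alpha)$ is a system of order $k+1$, congruent to $(f_\alpha)$ modulo $\cI^kL$.

Starting from $k=1$ and passing to the limit, we get local sections $\widehat f_\alpha$ of
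$\widehat L$ on $\widehat X$ that lift $z$. They are nonzerodivisors modulo every power of $\cI$,
so $\widehat f_\alpha=u_{\alpha\beta}\widehat f_\beta$ for a unique cocycle $u_{\alpha\beta}$ with
values in $1+\widehat\cI$. Now $H^1(\widehat X,\widehat\cI)=0$. Indeed, $H^0(Y,\cO_Y)=\CC$, and
$H^1(\widehat X,\cO_{\widehat X})=H^1(X,\cO_X)$ injects into $H^1(Y,\cO_Y)$ by
Theorems~\ref{th:cd} and~\ref{th:Pic}. Hence $\log u_{\alpha\beta}=w_\alpha-w_\beta$ for some
sections $w_\alpha$ of $\widehat\cI$. The sections $\exp(-w_\alpha)\widehat f_\alpha$ glue to an
element of $H^0(\widehat X,\widehat L)=H^0(X,L)$ that restricts to $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $d=0$, the constant map is an extension. If $d\ge1$, choose general coordinates
$x_0,\dots,x_N$ on $\PP^N$ and use Proposition~\ref{p:lift} to extend each $\pi^*x_i$ to a section
$s_i\in H^0(X,L)$. The set $\{s_0=\dots=s_d=0\}$ is disjoint from $Y$. If it were nonempty, it
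would have dimension at least $\dim X-d-1\ge r$, contrary to Theorem~\ref{th:cd}. So the $s_i$
define a morphism $\widetilde\pi\colon X\to\PP^N$ extending $\pi$. Its image misses a linear space
of codimension $d+1$, and hence has dimension at most $d$. Being irreducible and containing
$\pi(Y)$, the image equals $\pi(Y)\subset Z$.

For uniqueness, let $d\ge0$ and consider two extensions. By Theorem~\ref{th:Pic}, they pull
$\cO_Z(1)$ back to the same line bundle $L$, and they are given by sections of $L$ with the same
restrictions to $Y$. A nonzero section of $L$ vanishing on $Y$ would give a nonzero section of
$\Sym^b\cN^*\otimes L$ for some $b\ge1$. Then $\ell L-bA$ would be effective on $Y$ by
Lemma~\ref{l:ell}. This is impossible, because
$(\ell L-bA)\cdot L^d\cdot A^{n-1}\cdot Y=-b\,L^d\cdot A^n\cdot Y<0$. So the two extensions
coincide.
\end{proof}

\end{document}
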